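\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\CR}{\mathcal R}
\newcommand{\WR}{\widetilde{\mathcal R}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vol}{\operatorname{vol}}

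\title[Counting points over groups of arbitrary rank]{Counting points in o-minimal structures over groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Pila--Wilkie theorem, the transcendental part of a set $X\sub\R^n$ definable in an o-minimal structure has few rational points. We show that the rationals can be replaced by any finitely generated group of real numbers, uniformly in its rank. Namely, a generalized arithmetic progression, or a convex progression, $A$ of rank $r$ meets the transcendental part of $X$ in at most $C^r|A|^\epsilon$ points, where $C$ depends only on $X$ and $\epsilon$. For convex progressions, an exponential factor is necessary. We deduce a Pila--Wilkie theorem over every finitely generated subfield of $\R$, and one for all finite sets $A$ with $|A+A|\le |A|^{1+o(1/\log\log|A|)}$. The results extend to dense pairs and to expansions by a dense independent set.
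\end{abstract}

\maketitle

\section{Introduction}

The counting theorem of Pila and Wilkie \cite{pw} is the main link between o-minimality and Diophantine geometry. It says that a definable set has few rational points of bounded height, apart from those on its connected infinite semialgebraic subsets. It has since been improved in two directions. In special structures the bound has been sharpened, as in the proof of Wilkie's conjecture \cite{bnz}. The class of sets has also been enlarged: Eleftheriou \cite{el} treated sets definable with the help of a dense set $P\sub\R$. The points being counted, however, have changed little. They are algebraic, or come from a $\Q$-vector space of bounded dimension \cite{pila}. For instance, when $P$ is independent, the theorem in \cite{el} never counts an element of $P$. In this paper, we ask which finite sets of real numbers can take the place of the rationals of bounded height, and we show that additive structure is enough.

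Throughout, $\CR$ is an o-minimal expansion of the real field, and `definable' means `definable in $\CR$ with parameters'. For background, see \cite{vdd-book}. The \emph{algebraic part} $X^{alg}$ of $X\sub\R^n$ is the union of its infinite connected semialgebraic subsets. The following standard notion plays the role of a height bound.

\begin{defn}
A \emph{convex progression of rank $r\ge1$} in $\R^n$ is a set
$$A=\phi(\Z^r\cap\Omega),$$
where $\Omega\sub\R^r$ is a symmetric convex body and $\phi:\R^r\to\R^n$ is an affine map.
\end{defn}

\noindent When $\Omega$ is a box, this is a generalized arithmetic progression
$$\{g_0+n_1g_1+\dots+n_rg_r:\ n_i\in\Z,\ |n_i|\le L_i\}.$$
Nothing is assumed about the vectors $g_i$, and $\phi$ need not be injective on $\Z^r\cap\Omega$. We think of $n$ as fixed and $r$ as large, so that $A$ typically generates a dense subgroup of $\R^n$.

For a finite set $A\sub\R$ and $k\ge1$, let $N_k(X,A)$ be the number of points of $X$ each of whose coordinates is a root of some nonzero polynomial $a_0+a_1x+\dots+a_kx^k$ with all $a_j\in A$. We can now state the main theorem.

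\begin{theorem}\label{main}
Let $X\sub\R^n$ be definable, $k\ge1$ and $\epsilon>0$. There is $C=C(X,k,\epsilon)$ such that the following hold for every $r\ge1$.
\begin{enumerate}
\item For every convex progression $A\sub\R^n$ of rank $r$,
$$|(X\sm X^{alg})\cap A|\le C^r|A|^\epsilon.$$
\item For every convex progression $A\sub\R$ of rank $r$,
$$N_k(X\sm X^{alg},A)\le C^r|A|^\epsilon.$$
\end{enumerate}
\end{theorem}

For $A=\Z\cap[-H,H]$, part (2) is the theorem of Pila--Wilkie ($k=1$) and its extension to algebraic points by Pila \cite{pila}. The case of bounded rank is also essentially in \cite{pila}; see \cite{bvdd}. There one pulls $X$ back to $\R^r$ and runs an induction on the dimension. This calls for parametrizations whose dimension and order of smoothness grow with $r$, and in a general o-minimal structure it gives no control of the constant as a function of $r$. The content of Theorem \ref{main} is the factor $C^r$. It cannot be replaced by a subexponential one, even for the graph of $\exp$ (Example \ref{sharp}). A version with blocks, uniform in definable families, is Theorem \ref{blocks}.

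We give two consequences, in both of which the rank is unbounded. The first concerns finitely generated fields. Such a subfield of $\R$ is a finite extension of $\Q(\tau)$, for some algebraically independent tuple $\tau\in\R^m$, $m\ge0$. If $\alpha$ is algebraic over $\Q(\tau)$, take an irreducible $F\in\Z[y_1,\dots,y_m,x]$ with $F(\tau,\alpha)=0$. As in transcendence theory, the \emph{size} of $\alpha$ is the maximum of $\deg_yF$ and the logarithms of the absolute values of the coefficients of $F$. Already $\Z[\tau]$ has at least $\exp(c_mt^{m+1})$ elements of size at most $t$, with $c_m>0$.

\begin{theorem}\label{fields}
Let $X\sub\R^n$ be definable, $\tau\in\R^m$ algebraically independent, $k\ge1$ and $\epsilon>0$. For $t\ge1$, the number of points of $X\sm X^{alg}$ whose coordinates have degree at most $k$ over $\Q(\tau)$ and size at most $t$ is
$$O_{X,m,k,\epsilon}\big(\exp(\epsilon t^{m+1})\big).$$
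\end{theorem}

\noindent The constant does not depend on $\tau$, so no transcendence measure is involved. In the second consequence, the only assumption on the points is combinatorial.

\begin{theorem}\label{doubling}
Let $X\sub\R^n$ be definable, $k\ge1$ and $\epsilon>0$. There is $C$ such that for every $K\ge3$ and every finite $A\sub\R$ with $|A+A|\le K|A|$, both $|(X\sm X^{alg})\cap A^n|$ and $N_k(X\sm X^{alg},A)$ are at most
$$K^{C\log\log K}\,|A|^\epsilon.$$
\end{theorem}

\noindent We expect the bound $K^C|A|^\epsilon$, but do not prove it. The factor $\log\log K$ comes only from Raghavan's form of the Freiman--Ruzsa theorem \cite{rag}, and the polynomial Freiman--Ruzsa conjecture over $\Z$ would remove it. For this it matters that Theorem \ref{main} allows all convex bodies, since that conjecture fails for boxes \cite{lr}.

Finally, we return to the setting of \cite{el}. There the \emph{algebraic trace part} $X^{alg}_t$ is defined as the union of the sets $X\cap T$, where $T$ is infinite, connected and semialgebraic, and $X$ is dense in $T$.

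\begin{theorem}\label{tame}
Let $P\sub\R$ be dense, and either an elementary substructure of $\CR$ or $\operatorname{dcl}$-independent. Theorems \ref{main}--\ref{doubling} hold for all $X$ definable in $\langle\CR,P\rangle$, with $X^{alg}_t$ in place of $X^{alg}$.
\end{theorem}

Let us compare these results with earlier work. For sets of small doubling and convex curves, incidence geometry gives bounds by a fixed power of $|A|$, as in \cite{enr}; see \cite{hrr} for the effect of higher convexity on sumsets. Harrison, Mudgal and Schmidt \cite{hms} obtain bounds polynomial in $K$ for subvarieties of powers of $\mathbb G_m$ or of an elliptic curve. They rely on uniform Mordell--Lang theorems, which have no counterpart for general definable sets. For points of positive transcendence degree, Binyamini, Hirata-Kohno, Kawashima and Salant \cite{bhks} conjecture bounds of Wilkie type in sharply o-minimal structures, outside a larger exceptional set. We know of no earlier form of Theorem \ref{fields} with $m\ge1$.

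The determinant method of Bombieri--Pila \cite{bp} does not apply directly to our problem, because a nonzero determinant with entries in a dense group can be arbitrarily small. We replace it by a statement in which definable sets do not appear.

\begin{defn}\label{def-split}
Let $\ell\ge1$ be an integer, $0<\rho<1$ and $\theta>0$. A nonempty finite set $T\sub\R^n$ is \emph{$(\ell,\rho,\theta)$-split} if there is a real polynomial $f$ of degree at most $\ell$ such that $|f|\ge1$ on at least $\rho|T|$ points of $T$, and $|f|\le\rho^\theta$ on at least $\rho|T|$ points of $T$.
\end{defn}

Thus polynomials obey an inequality of Remez type on a set which is not split.

\begin{theorem}\label{core}
Given $\ell,\rho,\theta$, there is $C$ with the following property. If $A\sub\R^n$ is a convex progression of rank $r$, then every nonempty $B\sub A$ has a subset $T$ which is not $(\ell,\rho,\theta)$-split and satisfies
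$$|T|\ge C^{-r}|A|^{-36\ell/\theta}|B|.$$
\end{theorem}

We prove Theorem \ref{core} in Sections \ref{sec-lattice} and \ref{sec-split}. The proof works with integer polynomials in $r$ variables of degree about $\ell r$, and involves no induction on $r$. It compares covolumes along a filtration by vanishing conditions, as in Bost's slope method \cite{bost}. The conditions are distributed unevenly among the points, in the spirit of \cite{tyz}. In Section \ref{sec-count}, we show that a set which is not split, and lies on a definable set with empty interior, has half of its points on an algebraic hypersurface. This needs one parametrization, of an order independent of $r$. Theorems \ref{main}--\ref{doubling} then follow. Theorem \ref{tame} is proved in Section \ref{sec-dense}, and Section \ref{sec-rank} discusses the factor $C^r$.

\vskip.2cm
\noindent\textbf{Notation.} We write $cl(X)$ and $int(X)$ for closure and interior, and call $X$ \emph{dense in} $W$ if $W\sub cl(X\cap W)$. Convex bodies are compact with nonempty interior, and `symmetric' means symmetric about $0$. A \emph{hypersurface of degree at most $\ell$} is the zero set of a nonzero real polynomial of degree at most $\ell$. A \emph{lattice} is a discrete subgroup $M$ of a finite-dimensional Euclidean space, not necessarily of full rank. Its span is $\R M$, its covolume in $\R M$ is $\det M$, and
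$$v(M)=\log\det M,\qquad v(\{0\})=0.$$
We put $0\log0=0$.

\section{Convex progressions and integer polynomials}\label{sec-lattice}

In this section, we put a convex progression in a normal form, and then estimate the integer polynomials on the resulting lattice. We can afford to lose a factor $C^r$, but not a factor $r^{cr}$, so we never choose a reduced basis.

\subsection{A normal form}
Parts (1)--(3) of the next fact are basic geometry of numbers; see \cite[Chapter 3]{tv}. Part (4) is Milman's theorem on $M$-ellipsoids \cite[Chapter 7]{pisier}, which was applied to convex progressions in \cite{manners}.

\begin{fact}\label{geom}
Let $\Omega\sub\R^r$ be a symmetric convex body and $\Gamma\sub\R^r$ a lattice.
\begin{enumerate}
\item A translate of $t\Omega$ contains at most $(4t+1)^r|\Gamma\cap\Omega|$ points of $\Gamma$.
\item If $\rk\Gamma=r$, then $|\Gamma\cap\Omega|\ge\vol(\frac12\Omega)/\det\Gamma$.
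\item If $\rk\Gamma=j\ge1$, then $\Gamma$ has a nonzero vector of norm at most $\sqrt j\,(\det\Gamma)^{1/j}$.
\item There is a symmetric ellipsoid $E$ such that each of $\Omega$ and $E$ is covered by at most $c^r$ translates of the other, where $c$ is an absolute constant.
\end{enumerate}
\end{fact}

\begin{fact}\label{singular}
Let $M$ be a lattice and $L$ a linear map from $\R M$ to a Euclidean space, such that $L(M)$ is discrete. Then $M\cap\ker L$ spans $\ker L$, and
$$v(L(M))+v(M\cap\ker L)=v(M)+\sum_s\log s,$$
where $s$ runs over the nonzero singular values of $L$, with multiplicity.
\end{fact}
\begin{proof}
The first claim follows by comparing ranks. Hence the orthogonal projection of $M$ to $(\ker L)^\perp$ has covolume $\det M/\det(M\cap\ker L)$. On that subspace, $L$ multiplies volumes by $\prod s$.
\end{proof}

The proof of the next lemma combines two known devices: passing to a random sublattice, as in \cite{dk}, and the greedy refinement of Rogers \cite{rogers}.

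\begin{lemma}\label{normal}
There is an absolute constant $c_0>1$ with the following property. Let $A\sub\R^n$ be a convex progression of rank $r$, and $B\sub A$ nonempty. Then there are a lattice $\Lambda\sub\R^r$ of rank $r$, a set $S\sub\Lambda$ and an affine map $\psi:\R^r\to\R^n$ such that:
\begin{enumerate}
\item $\psi$ maps $S$ injectively into $B$, and $|S|\ge c_0^{-r}|B|$;
\item $\|z\|\le2\sqrt r$ for all $z\in S$;
\item every class of $\Lambda/2\Lambda$ contains a vector of norm at most $2\sqrt r$;
\item $1/\det\Lambda\le c_0^r|A|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=\phi(\Z^r\cap\Omega)$. Let $N\sub\Z^r$ be the group of integer vectors killed by the linear part of $\phi$, and $m=|N\cap\Omega|$. By Fact \ref{geom}(1), the fibers of $\phi$ on $\Z^r\cap\Omega$ have at most $5^rm$ points, and then
$$|\Z^r\cap3\Omega|\le13^r|\Z^r\cap\Omega|\le65^rm|A|.$$
Choose a prime $p$ with $m<p\le2m$. The points of $N\cap\Omega$ are distinct modulo $p$. Indeed, if two of them differed by $pw$ with $0\ne w\in\Z^r$, then $N\cap\Omega$ would contain $jw$ for all integers $|j|\le p/2$, and these are more than $m$ points.

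Let $\lambda:\Z^r\to\F_p$ be a uniformly random affine function. Its values at two points which are distinct modulo $p$ are uniform and independent. Every $b\in B$ has $m$ preimages in $\Z^r\cap2\Omega$ which form a translate of $N\cap\Omega$. The number of zeros of $\lambda$ among them has mean $\mu=m/p\ge1/2$ and second moment at most $\mu+\mu^2$, so it is positive with probability at least $1/3$. Therefore, with probability at least $1/5$, at least $|B|/6$ points of $B$ have a preimage in $2\Omega$ at which $\lambda$ vanishes. With probability at least $5/6$, the function $\lambda$ has at most $6\cdot65^r|A|$ zeros in $3\Omega$. Fix $\lambda$ with both properties, and choose one such preimage for each of these points of $B$. The zero set of $\lambda$ is a coset $u+\Gamma$, with $u\in2\Omega$ and $\Gamma$ of finite index in $\Z^r$. Hence $|\Gamma\cap\Omega|\le6\cdot65^r|A|$.

Let $E$ be given by Fact \ref{geom}(4) for the body $2\Omega$. By Fact \ref{geom}(1), we have $|\Gamma\cap E|\le(9c)^r|\Gamma\cap\Omega|\le c_0^r|A|$, for a suitable $c_0$. Some translate of $E$ contains at least $c^{-r}|B|/6$ of the chosen preimages. Subtract one of them, $z_0$, from all of them, to get a set $S\sub\Gamma\cap2E$, and put $\psi(z)=\phi(z+z_0)$. After a linear change of coordinates, $E$ is the ball of radius $\sqrt r$. This gives (1) and (2).

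Now consider the lattices $\Lambda\supseteq\Gamma$ with $\Lambda\cap E=\Gamma\cap E$. Since $\frac12E$ contains a unit cube, Fact \ref{geom}(2) shows that they all satisfy (4). So we may choose one with $[\Lambda:\Gamma]$ maximal. If $w\in\Lambda\sm2\Lambda$, then $\Lambda\cup(\frac12w+\Lambda)$ is a larger lattice, so $\frac12w+\Lambda$ meets $E$. Thus $w+2\Lambda$ meets $2E$, which proves (3).
\end{proof}

\subsection{Integer polynomials}
Fix $A$ and $\Lambda$ as in Lemma \ref{normal}. Let $\CO$ be the ring of polynomials on $\R^r$ which have integer coefficients in the coordinates given by a basis of $\Lambda$. It does not depend on the basis, and it is stable under translation by $\Lambda$. Let $\CO_d$ consist of its elements of degree at most $d$.

We use the Fischer inner product on real polynomials. That is, the monomials $z^\alpha$ in the \emph{standard} coordinates of $\R^r$ are orthogonal, and $\|z^\alpha\|^2=\alpha!$. Then $\CO_d$ is a lattice of rank $\binom{r+d}{r}\le2^{r+d}$. For $u\in\R^r$, we write $F_{u,j}$ for the homogeneous part of degree $j$ of the polynomial $z\mapsto F(u+z)$.

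\begin{lemma}\label{translate}
If $\deg F\le d$ and $\|u\|\le2\sqrt r$, then $\|F_{u,j}\|\le e^{2\sqrt{rd}}\|F\|$ for all $j$.
\end{lemma}
\begin{proof}
Since $\|\partial_iz^\alpha\|^2=\alpha_i\,\alpha!$, we have $\sum_i\|\partial_iF\|^2\le d\|F\|^2$. So the derivative $\partial_u$ has operator norm at most $\|u\|\sqrt d$ on polynomials of degree at most $d$. Translation by $u$ equals $\exp(\partial_u)$, and taking a homogeneous part is an orthogonal projection.
\end{proof}

The next lemma is our form of Liouville's inequality. We need the Schwartz--Zippel lemma with multiplicities, over $\F_2$.

\begin{fact}[\cite{dkss}]\label{sz}
The multiplicities of a nonzero polynomial in $\F_2[x_1,\dots,x_r]$ of degree at most $d$, at the points of $\F_2^r$, add up to at most $d\,2^{r-1}$.
\end{fact}

\begin{lemma}\label{liouville}
Every nonzero $F\in\CO_d$ satisfies $\|F\|\ge e^{-7\sqrt{rd}}\ge e^{-4(r+d)}$.
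\end{lemma}
\begin{proof}
By induction on $d$, the case $d=0$ being clear. Let $d\ge1$. We may assume that $F\notin2\CO$. By Fact \ref{sz}, the reduction of $F$ modulo $2$ has multiplicity at most $d/2$ at some point of $\Lambda/2\Lambda$. By Lemma \ref{normal}(3), this point has a representative $u$ with $\|u\|\le2\sqrt r$. Then $F_{u,j}$ is a nonzero element of $\CO_j$, for some $j\le d/2$. By the inductive hypothesis and Lemma \ref{translate},
$$e^{-7\sqrt{rd/2}}\le\|F_{u,j}\|\le e^{2\sqrt{rd}}\|F\|.$$
It remains to note that $7/\sqrt2+2<7$.
\end{proof}

We will use all degrees at once, giving degree $d$ the weight $q^d$. The reason is that raising the degree by $\ell$ then changes the weight by a fixed factor, whatever $r$ is.

\begin{lemma}\label{average}
Let $\ell\ge1$, $q=2^{-1/\ell}$ and $h_0=\sum_{d\ge0}q^d\rk\CO_d$. Then $\log h_0=O_\ell(r)$, and
$$\sum_dq^d(r+d)\rk\CO_d=O_\ell(r)\,h_0,\qquad\sum_dq^dv(\CO_d)\le\big(2\ell\log|A|+O_\ell(r)\big)h_0.$$
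\end{lemma}
\begin{proof}
We have $h_0=(1-q)^{-r-1}$. Give probability $q^d/h_0$ to each pair $(d,\alpha)$ with $\alpha\in\N^r$ and $|\alpha|\le d$. Then $\alpha_1,\dots,\alpha_r$ and $d-|\alpha|$ are independent geometric variables of mean $q/(1-q)\le2\ell$. So the means of $r+d$ and of $\log\alpha!$ are $O_\ell(r)$, and the mean of $|\alpha|/r$ is at most $2\ell$. A linear substitution $g$ acts on the forms of degree $j$ with determinant $(\det g)^{jn_j/r}$, where $n_j$ is the dimension of the space of those forms. Hence
$$v(\CO_d)=\sum_{|\alpha|\le d}\Big(\frac12\log\alpha!+\frac{|\alpha|}{r}\log\frac1{\det\Lambda}\Big),$$
and we conclude by Lemma \ref{normal}(4).
\end{proof}

\section{Split sets}\label{sec-split}

In this section, we prove Theorem \ref{core}. Fix $\ell,\rho,\theta$ and $B\sub A$, and take $\Lambda,S,\psi$ from Lemma \ref{normal}. We keep the notation $\CO$, $q$ and $h_0$. `Split' means `$(\ell,\rho,\theta)$-split', and implied constants depend only on $\ell,\rho,\theta$.

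Let $t$ be the largest cardinality of a subset of $S$ which is not split. Singletons are not split, so $t\ge1$. If $T\sub S$ is not split, then neither is $\psi(T)\sub B$, because $\psi$ is affine and injective on $T$. It therefore suffices to prove that
\begin{equation}\label{goal}
\log(|S|/t)\le\frac{36\ell}{\theta}\log|A|+O(r).
\end{equation}

The idea is the following. Consider a lattice of polynomial functions on a split set, and restrict it to each of the two parts given by Definition \ref{def-split}. One of the two restrictions must either lose a fixed proportion of the rank, or contract the lattice strongly in a fixed proportion of the directions. The first alternative cannot occur often, since $\log h_0=O(r)$. The second cannot occur often, by Lemmas \ref{liouville} and \ref{average}.

\subsection{Modules on a finite set}

\begin{defn}\label{def-module}
Let $T\sub S$. A \emph{module on $T$} consists of finite-dimensional Euclidean spaces $E_z$, $z\in T$, and a sequence $M=(M_d)_{d\ge0}$ of subgroups of the orthogonal sum $\bigoplus_{z\in T}E_z$, such that for all $d,j\ge0$:
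\begin{enumerate}
\item $\CO_jM_d\sub M_{d+j}$, where a polynomial $F$ acts on $E_z$ as the scalar $F(z)$;
\item every nonzero component of an element of $M_d$ has norm at least $e^{-4(r+d)}$;
\item $\rk M_d\le2^{r+d}$.
\end{enumerate}
\end{defn}

By (2), each $M_d$ is a lattice, and by (1), $M_d\sub M_{d+1}$. By (2), (3) and Fact \ref{geom}(3),
\begin{equation}\label{lower}
v(M_d)+5(r+d)\rk M_d\ge0.
\end{equation}
We define
$$h(M)=\sum_dq^d\rk M_d,\qquad\delta(M)=\sum_dq^d(r+d)\rk M_d,\qquad\chi(M)=\sum_dq^dv(M_d).$$
These series converge absolutely: for large $d$, the rank of $M_d$ is constant and $v(M_d)$ is non-increasing, and we have the lower bound \eqref{lower}.

For $U\sub T$, let $\pi_U$ be the projection onto $\bigoplus_{z\in U}E_z$. The groups $\pi_U(M_d)$ form a module $M|U$ on $U$, and the groups $M_d\cap\ker\pi_U$ form a module $M^U$ on $T\sm U$. We have
$$h(M)=h(M|U)+h(M^U),\qquad\delta(M)=\delta(M|U)+\delta(M^U).$$
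By Fact \ref{singular},
\begin{equation}\label{gain}
\chi(M)=\chi(M|U)+\chi(M^U)+g(U),\qquad g(U)=\sum_dq^d\sum_s\log\frac1s,
\end{equation}
where $s$ runs over the nonzero singular values of $\pi_U$ on $\R M_d$. As $s\le1$, all terms of $g(U)$ are nonnegative.

Set
$$a=\theta/12,\qquad b=6a\log(1/\rho),$$
so that $\rho^\theta=e^{-2b}$. The next lemma is the only place where the splitting polynomial is used.

\begin{lemma}\label{contract}
Let $M$ be a module on $T$, with $h=h(M)>0$. Let $U_1,U_2\sub T$, and let $f$ be a real polynomial of degree at most $\ell$ with $|f|\ge1$ on $U_1$ and $|f|\le e^{-2b}$ on $U_2$. Then, for some $U\in\{U_1,U_2\}$,
$$h(M|U)\le\tfrac56h\qquad\text{or}\qquad g(U)\ge\tfrac16bh.$$
\end{lemma}
\begin{proof}
Suppose not. Let $N_{i,d}\sub\R M_d$ be spanned by the singular vectors of $\pi_{U_i}$ on $\R M_d$ whose singular value exceeds $e^{-b}$. Thus $\|\pi_{U_i}w\|>e^{-b}\|w\|$ for all nonzero $w\in N_{i,d}$. Count singular values in degree $d$ with weight $q^d$. Those equal to $0$ have total weight $h(M^{U_i})<h/6$. Those in $(0,e^{-b}]$ have total weight at most $g(U_i)/b<h/6$. Hence, taking codimensions in $\R M_d$,
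$$\sum_dq^d\codim N_{i,d}<h/3\qquad(i=1,2).$$
Let $0\ne w\in N_{1,d}$. Since $f\in\R\CO_\ell$, we have $fw\in\R M_{d+\ell}$. Moreover,
$$\|fw\|\ge\|\pi_{U_1}w\|>e^{-b}\|w\|,\qquad\|\pi_{U_2}(fw)\|\le e^{-2b}\|w\|<e^{-b}\|fw\|.$$
So $fw\notin N_{2,d+\ell}$. It follows that $\dim N_{1,d}\le\codim N_{2,d+\ell}$. Since $q^{-\ell}=2$,
$$\tfrac23h<\sum_dq^d\dim N_{1,d}\le2\sum_dq^{d+\ell}\codim N_{2,d+\ell}<\tfrac23h,$$
a contradiction.
\end{proof}

To iterate Lemma \ref{contract}, we must prevent the rank of a module from concentrating on a few points.

\begin{defn}
Let $D>0$. A module $M$ on $T$ is \emph{$D$-spread} if $h(M^U)\le|T\sm U|/D$ for all $U\sub T$.
\end{defn}

If $M$ is $D$-spread, then $h(M)\le|T|/D$, and every $M^U$ is again $D$-spread.

\begin{lemma}\label{extract}
Let $M$ be a module on $T$, and $T'\sub T$ a nonempty set with $h(M|T')\le|T'|/D$. Then $M|U$ is $D$-spread for some nonempty $U\sub T'$.
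\end{lemma}
\begin{proof}
Take $U$ minimal among the nonempty subsets of $T'$ with $h(M|U)\le|U|/D$. Every proper subset $U'$ of $U$, including the empty one, satisfies $h(M|U')\ge|U'|/D$. Hence $h((M|U)^{U'})=h(M|U)-h(M|U')\le|U\sm U'|/D$.
\end{proof}

\begin{prop}\label{induction}
Let $D>0$, let $M$ be a $D$-spread module on $T\sub S$, and $h=h(M)$. Then
$$\chi(M)+(5+a+b)\,\delta(M)+b\,h\log h\ \ge\ a\,h\log(D/t).$$
\end{prop}
\begin{proof}
We work by induction on $|T|$, for all $D$ at once. If $h=0$, both sides vanish. Assume $h>0$.\smallskip

\noindent Case I: $|T|\le t$. Then $D/t\le1/h$. Let $d_0$ be least with $M_{d_0}\ne0$. We have $h\ge q^{d_0}\ge e^{-d_0}$ and $\delta(M)\ge d_0h$, and so $\delta(M)\ge h\log(1/h)$. Also, $\chi(M)+5\delta(M)\ge0$ by \eqref{lower}. Thus the left side is at least $ah\log(1/h)$, as needed.\smallskip

\noindent Case II: $|T|>t$. Then $T$ is split. Take $T_1,T_2\sub T$, each with at least $\rho|T|$ points, and $f$ of degree at most $\ell$, with $|f|\ge1$ on $T_1$ and $|f|\le e^{-2b}$ on $T_2$. The sets $T_i$ are nonempty and disjoint, and
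$$h(M|T_i)\le h\le|T|/D\le|T_i|/(\rho D).$$
By Lemma \ref{extract}, there are nonempty $U_i\sub T_i$ such that $M|U_i$ is $\rho D$-spread. Let $U\in\{U_1,U_2\}$ be given by Lemma \ref{contract}, and write $h(M|U)=ph$. Then
\begin{equation}\label{step}
g(U)-bh\,p\log p\ \ge\ \tfrac16bhp\ =\ a\,ph\log(1/\rho).
\end{equation}
Indeed, both $g(U)$ and $-p\log p$ are nonnegative. If $p\le5/6$, then $-p\log p\ge p(1-p)\ge p/6$, and otherwise $g(U)\ge bh/6$.

Both $U$ and $T\sm U$ are smaller than $T$. Apply the inductive hypothesis to the $\rho D$-spread module $M|U$ and to the $D$-spread module $M^U$, and add the two inequalities. Using \eqref{gain} and $(1-p)\log(1-p)\le0$, we obtain
\begin{multline*}
\chi(M)-g(U)+(5+a+b)\,\delta(M)+b\,h\log h+bh\,p\log p\\
\ge a\,h\log(D/t)-a\,ph\log(1/\rho).
\end{multline*}
Adding \eqref{step} finishes the proof.
\end{proof}

\subsection{Filtering the polynomial ring}
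We know the covolume of $\CO_d$, but not of its quotients. So we cut all of $\CO$ into spread modules, by imposing vanishing conditions of higher and higher order.

\begin{proof}[Proof of Theorem \ref{core}]
Put $D=|S|/h_0$. For a function $m:S\to\N$, let
$$I(m)_d=\{F\in\CO_d:\ F_{z,j}=0\text{ for all $z\in S$ and $j<m(z)$}\}.$$
Let $M(m)_d$ be the image of $I(m)_d$ under the map $F\mapsto(F_{z,m(z)})_{z\in S}$. Here $E_z$ is the space of forms of degree $m(z)$, with the Fischer norm. Then $M(m)$ is a module on $S$. Indeed, for $F\in I(m)_d$ and $G\in\CO_j$, we have $GF\in I(m)_{d+j}$ and $(GF)_{z,m(z)}=G(z)F_{z,m(z)}$, which gives Definition \ref{def-module}(1). Condition (2) is Lemma \ref{liouville}, as $F_{z,m(z)}\in\CO_d$. Finally, $\rk M(m)_d\le\rk\CO_d$. This gives (3), and also $h(M(m))\le h_0=|S|/D$.

Define functions $m_i:S\to\N$, for $i\ge1$, as follows. Let $m_1=0$. Given $m_i$, use Lemma \ref{extract} to choose a nonempty $U_i\sub S$ such that
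$$M^{(i)}=M(m_i)|U_i$$
is $D$-spread. Obtain $m_{i+1}$ from $m_i$ by adding $1$ on $U_i$. For each $d$, we have an exact sequence
$$0\to I(m_{i+1})_d\to I(m_i)_d\to M^{(i)}_d\to0.$$
By Lemmas \ref{normal}(2) and \ref{translate}, the linear map which induces the surjection has norm at most $|S|^{1/2}e^{r+d}$. So Fact \ref{singular} gives
$$v(M^{(i)}_d)\le v(I(m_i)_d)-v(I(m_{i+1})_d)+\big(r+d+\tfrac12\log|S|\big)\rk M^{(i)}_d.$$
We have $I(m_1)_d=\CO_d$. Since $\sum_zm_i(z)$ increases strictly with $i$, eventually some $m_i(z)$ exceeds $d$, and then $I(m_i)_d=0$. Summing over $i$, we therefore get
$$\sum_i\rk M^{(i)}_d=\rk\CO_d,\qquad\sum_iv(M^{(i)}_d)\le v(\CO_d)+\big(r+d+\tfrac12\log|S|\big)\rk\CO_d.$$
Multiply by $q^d$ and sum over $d$. The order of summation may be changed, by \eqref{lower}. By Lemma \ref{average}, and since $|S|\le|A|$,
$$\sum_ih(M^{(i)})=h_0,\quad\sum_i\delta(M^{(i)})=O(r)h_0,\quad\sum_i\chi(M^{(i)})\le\big(3\ell\log|A|+O(r)\big)h_0.$$
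Now apply Proposition \ref{induction} to each $M^{(i)}$, bound $\log h(M^{(i)})$ above by $\log h_0=O(r)$, and sum over $i$. After dividing by $h_0$, we obtain
$$a\log(D/t)\le3\ell\log|A|+O(r).$$
Since $a=\theta/12$ and $\log D=\log|S|-O(r)$, this is \eqref{goal}.
\end{proof}

\section{Point counting}\label{sec-count}

In this section, we prove Theorems \ref{main}--\ref{doubling}. We first cover the points by hypersurfaces, and then by blocks.

\subsection{Hypersurfaces}
We use the o-minimal Yomdin--Gromov theorem, in its uniform version.

\begin{fact}[{\cite[Section 5]{pw}}]\label{yg}
Let $\CY$ be a definable family of subsets of $[-1,1]^N$ of dimension at most $j$, where $j\ge1$, and let $s\ge1$. There is an integer $J$ such that every $Y\in\CY$ is covered by the images of $J$ maps $(0,1)^j\to\R^N$ of class $C^s$, whose partial derivatives of order at most $s$ are bounded by $J$.
\end{fact}

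\begin{lemma}\label{separate}
Let $n\ge2$, let $\CX$ be a definable family of subsets of $\R^n$ with empty interior, and $\gamma>0$. There are $\ell,\rho,\theta$, with $36\ell/\theta\le\gamma$, such that the following holds. If $X\in\CX$, and $T\sub X$ is finite, nonempty and not $(\ell,\rho,\theta)$-split, then at least half of $T$ lies on one hypersurface of degree at most $\ell$.
\end{lemma}
\begin{proof}
We first choose the parameters. Given $\ell$, let $V$ be the space of real polynomials on $\R^n$ of degree at most $\ell$, and $N=\dim V=\binom{\ell+n}{n}$. Let $s$ be the largest integer with $\binom{s+n-2}{n-1}<N$, and $\theta=s/(2n-2)$. As $\ell\to\infty$, the number $s$ grows like $\ell^{n/(n-1)}$. So we can fix $\ell$ with $36\ell/\theta\le\gamma$. The sets
$$\Phi(X)\cap[-1,1]^N,\qquad X\in\CX,\ \Phi\in V^N,$$
form a definable family of sets of dimension at most $n-1$. Let $J$ be given by Fact \ref{yg} for this family and for $s$. Put $\rho=1/(2Jm^{n-1})$, where $m$ is an integer so large that
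$$\rho\le\frac1{2N}\qquad\text{and}\qquad NJn^sm^{-s}\le(2J)^{-\theta}m^{-s/2}=\rho^\theta.$$

Now let $T\sub X$ be finite and nonempty, and suppose that no hypersurface of degree at most $\ell$ contains half of $T$. We show that $T$ is split. For $f\in V$, let $\nu(f)$ be the $\lceil\rho|T|\rceil$-th largest of the numbers $|f(x)|$, $x\in T$, listed with repetition. Then $|f|\ge\nu(f)$ on at least $\rho|T|$ points of $T$, and $|f|>\nu(f)$ on fewer than $\rho|T|$ points. In particular, $\nu(f)>0$ for $f\ne0$. Since $\nu$ is continuous and $\nu(cf)=|c|\nu(f)$, the set $\{\nu\le1\}$ is a compact neighborhood of $0$ in $V$.

As in the construction of an Auerbach basis, choose $f_1,\dots,f_N$ in this set with $|\det(f_1,\dots,f_N)|$ maximal. Replacing $f_i$ by $f/\nu(f)$, for $f=\sum_jc_jf_j\ne0$, multiplies the determinant by $c_i/\nu(f)$. Hence
\begin{equation}\label{auerbach}
\nu\Big(\sum_ic_if_i\Big)\ge\max_i|c_i|.
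\end{equation}

Let $\Phi=(f_1,\dots,f_N)$. Since $N\rho\le1/2$, at least half of the points $x\in T$ satisfy $\Phi(x)\in[-1,1]^N$. Cover $\Phi(X)\cap[-1,1]^N$ as in Fact \ref{yg}, and divide $(0,1)^{n-1}$ into $m^{n-1}$ cubes of side $1/m$. For one of the $J$ maps $\varphi$ and one of the cubes $Q$, we have $\Phi(x)\in\varphi(Q)$ for at least $\rho|T|$ points $x\in T$.

There are $\binom{s+n-2}{n-1}<N$ partial derivatives of order less than $s$ in $n-1$ variables. So there is $c\in\R^N$, with $\max_i|c_i|=1$, such that all these derivatives of $\sum_ic_i\varphi_i$ vanish at the center of $Q$. By Taylor's formula, $|\sum_ic_i\varphi_i|\le NJn^sm^{-s}\le\rho^\theta$ on $Q$. Therefore $f=\sum_ic_if_i$ satisfies $|f|\le\rho^\theta$ on at least $\rho|T|$ points of $T$. By \eqref{auerbach}, it also satisfies $|f|\ge1$ on at least $\rho|T|$ points, as required.
\end{proof}

\begin{prop}\label{hyper}
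Let $n\ge1$, let $\CX$ be a definable family of subsets of $\R^n$ with empty interior, and $\epsilon>0$. There are $\ell$ and $C$ such that for every $X\in\CX$ and every convex progression $A\sub\R^n$ of rank $r$, the set $X\cap A$ is covered by at most $C^r|A|^\epsilon$ hypersurfaces of degree at most $\ell$.
\end{prop}
\begin{proof}
If $n=1$, the members of $\CX$ are finite of bounded cardinality, and the statement is clear. Let $n\ge2$, and take $\ell,\rho,\theta$ from Lemma \ref{separate} for $\gamma=\epsilon/2$. Let $C_1$ be given by Theorem \ref{core}, and put $L=2C_1^r|A|^{\epsilon/2}$. By these two results, every nonempty $B\sub X\cap A$ has at least $|B|/L$ points on one hypersurface of degree at most $\ell$. Start with $B=X\cap A$, remove those points, and repeat. No point is left after at most $L\log|A|+1$ steps, and $\log|A|=O_\epsilon(|A|^{\epsilon/2})$.
\end{proof}

\subsection{Blocks}
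We use a slight variant of Pila's notion of a block \cite{pila}.

\begin{defn}
A \emph{block} is a nonempty connected definable set which is relatively open in some semialgebraic set.
\end{defn}

\begin{lemma}\label{twopoints}
Any two points of a block $W$ lie in a connected semialgebraic subset of $W$ which is open in $W$.
\end{lemma}
\begin{proof}
Let $W$ be open in the semialgebraic set $Z$, and $w\in W$. If $O$ is a small open ball around $w$, then the component of $w$ in $O\cap Z$ is a connected semialgebraic open subset of $W$. As $W$ is connected, any two of its points are joined by a finite chain of such sets. Take the union of the chain.
\end{proof}

Since the degree in Proposition \ref{hyper} does not depend on $r$, the usual induction now applies. We follow the form given to it in \cite{bvdd}.

\begin{theorem}\label{blocks}
Let $\CX$ be a definable family of subsets of $\R^n$, and $\epsilon>0$. There is $C$ such that for every $X\in\CX$ and every convex progression $A\sub\R^n$ of rank $r$, the set $X\cap A$ is covered by at most $C^r|A|^\epsilon$ blocks contained in $X$.
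\end{theorem}
\begin{proof}
By induction on $n$, the case $n=0$ being trivial. The connected components of $int(X)$ are blocks, and their number is bounded on $\CX$. By Proposition \ref{hyper}, the set $(X\sm int(X))\cap A$ is covered by at most $C_1^r|A|^{\epsilon/2}$ hypersurfaces of degree at most $\ell$. By cell decomposition in the real field, each of them is a union of boundedly many cells $Z$ of dimension less than $n$, all taken from one semialgebraic family.

For such a $Z$, there is a coordinate projection $\pi:\R^n\to\R^{\dim Z}$ which maps $Z$ homeomorphically onto its image. The sets $\pi(X\cap Z)$ belong to finitely many definable families, depending only on $\CX$ and $\ell$. Also, $\pi(A)$ is a convex progression of rank $r$ with $|\pi(A)|\le|A|$. By the inductive hypothesis, $\pi(X\cap Z)\cap\pi(A)$ is covered by at most $C_2^r|A|^{\epsilon/2}$ blocks $W\sub\pi(X\cap Z)$. The sets $Z\cap\pi^{-1}(W)$ are blocks contained in $X$, and they cover $X\cap Z\cap A$. Multiplying the bounds gives the theorem.
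\end{proof}

\begin{cor}\label{images}
Let $X\sub\R^n$ be definable, $\xi:Y\sub\R^m\to\R^n$ a semialgebraic map, and $\epsilon>0$. There is $C$ such that for every convex progression $A\sub\R^m$ of rank $r$,
$$|(X\sm X^{alg})\cap\xi(Y\cap A)|\le C^r|A|^\epsilon.$$
\end{cor}
\begin{proof}
After partitioning $Y$, we may assume that $\xi$ is continuous. Apply Theorem \ref{blocks} to $\xi^{-1}(X)$, and let $W$ be one of the blocks. If $\xi$ is constant on $W$, then $W$ contributes at most one point. If not, then by Lemma \ref{twopoints} every $w\in W$ lies in a connected semialgebraic $W'\sub W$ on which $\xi$ is not constant. Then $\xi(W')\sub X$ is infinite, connected and semialgebraic, and so $\xi(w)\in X^{alg}$.
\end{proof}

\subsection{The counting theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Corollary \ref{images} for the identity map. For (2), let $m=(k+1)n$, and view a point of $\R^m$ as a tuple of $n$ polynomials of degree at most $k$. For $j\in\{1,\dots,k\}^n$, let $\xi_j$ be the semialgebraic map whose $i$-th coordinate is the $j_i$-th smallest real root of the $i$-th polynomial. It is defined where all $n$ polynomials are nonzero and these roots exist. Every point counted by $N_k(X\sm X^{alg},A)$ is a value of some $\xi_j$ at a point of $A^m$. The set $A^m$ is a convex progression of rank $mr$ and cardinality $|A|^m$. Apply Corollary \ref{images} to each $\xi_j$, with $\epsilon/m$ in place of $\epsilon$.
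\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Let $A$ be the set of values at $\tau$ of the integer polynomials in $m$ variables with degree at most $t$ and coefficients bounded by $e^t$. It is a convex progression of rank $r\le(2t)^m$, and $\log|A|\le3rt$. The points in question are all counted by $N_k(X\sm X^{alg},A)$. By Theorem \ref{main}(2), with exponent $2^{-m}\epsilon/6$, their number is at most
$$\exp\big((2t)^m\log C+\tfrac12\epsilon t^{m+1}\big)=O\big(\exp(\epsilon t^{m+1})\big).\qedhere$$
\end{proof}

For Theorem \ref{doubling} we need the following result. It is stated in \cite{rag} for coset progressions in any abelian group; in $\R$, finite subgroups are trivial.

\begin{fact}[\cite{rag}]\label{freiman}
Let $K\ge3$, and let $A\sub\R$ be finite and nonempty with $|A+A|\le K|A|$. Then, for some $\kappa=O(\log K\log\log K)$, the set $A$ is covered by at most $e^\kappa$ translates of a convex progression $Q$ of rank at most $\kappa$ with $|Q|\le e^\kappa|A|$.
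\end{fact}

\begin{proof}[Proof of Theorem \ref{doubling}]
By Fact \ref{freiman}, for every $m$, the set $A^m$ is covered by at most $e^{m\kappa}$ convex progressions of rank at most $m\kappa$ and cardinality at most $e^{m\kappa}|A|^m$. Apply Corollary \ref{images} to each of them, with exponent $\epsilon/m$ and the maps used in the proof of Theorem \ref{main}. The total is at most $e^{O(\kappa)}|A|^\epsilon$.
\end{proof}

\begin{remark}
The polynomial Freiman--Ruzsa conjecture predicts that $\kappa=O(\log K)$ is possible in Fact \ref{freiman}. The same proof would then give $K^C|A|^\epsilon$.
\end{remark}

\section{Expansions by a dense set}\label{sec-dense}

In this section, we prove Theorem \ref{tame}. Let $\WR=\langle\CR,P\rangle$ be as in that theorem. We use only the following property of $\WR$, so the proof applies to every expansion of $\CR$ which has it. As before, `definable' refers to $\CR$.

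\begin{fact}\label{opencore}
The closures of the members of a family definable in $\WR$ all belong to one family definable in $\CR$.
\end{fact}
\begin{proof}
In every elementary extension of $\WR$, a closed set which can be defined using $P$ can also be defined, with parameters, without it. See \cite{vdd-dense} and \cite{dms1} for dense pairs, and \cite{dms2} for independent sets. By compactness, finitely many formulas suffice for the closures of all members of a given family.
\end{proof}

\begin{prop}\label{denseblocks}
Let $\CX$ and $\CY$ be families of subsets of $\R^n$, definable in $\WR$ and in $\CR$ respectively, and let $\epsilon>0$. There is $C$ such that for all $X\in\CX$, $Y\in\CY$ and every convex progression $A\sub\R^n$ of rank $r$, the set $X\cap Y\cap A$ is covered by at most $C^r|A|^\epsilon$ blocks $W\sub Y$ in which $X$ is dense.
\end{prop}
\begin{proof}
We argue by induction on $n$, as for Theorem \ref{blocks}. By Fact \ref{opencore}, the sets $Y'=Y\cap cl(X)$ belong to one definable family. The components of $int(Y')$ are boundedly many blocks, contained in $Y$, in which $X$ is dense. Cover $(Y'\sm int(Y'))\cap A$ by hypersurfaces using Proposition \ref{hyper}, and cut these into cells $Z$ with projections $\pi$, as before. Apply the inductive hypothesis to the pair $\pi(X\cap Z)$, $\pi(Y\cap Z)$ and to $\pi(A)$. Each resulting block $W$ is contained in $\pi(Y\cap Z)$, so $\pi$ maps $Z\cap\pi^{-1}(W)$ homeomorphically onto it. Hence $Z\cap\pi^{-1}(W)$ is a block contained in $Y$, in which $X$ is dense. These blocks cover $X\cap Y\cap Z\cap A$.
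\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Theorems \ref{main}--\ref{doubling} were deduced from Corollary \ref{images}. So it suffices to prove that corollary for $X$ definable in $\WR$, with $X^{alg}_t$ in place of $X^{alg}$. We may assume that $\xi:Y\to\R^n$ is continuous. Apply Proposition \ref{denseblocks} to the pair $\xi^{-1}(X)$, $Y$. A block on which $\xi$ is constant contributes at most one point. Let $W$ be any other block, and $w\in W\cap\xi^{-1}(X)$. By Lemma \ref{twopoints}, $w$ lies in a connected semialgebraic set $W'$, open in $W$, on which $\xi$ is not constant. Then $\xi^{-1}(X)$ is dense in $W'$, and so $X$ is dense in the infinite connected semialgebraic set $\xi(W')$. Hence $\xi(w)\in X^{alg}_t$.
\end{proof}

\section{The dependence on the rank}\label{sec-rank}

We end by showing that, for small $\epsilon$, the factor $C^r$ in Theorem \ref{main}(1) cannot be replaced by $e^{o(r)}$. The use of units in towers of number fields is borrowed from the counterexample to the sum-product conjecture over $\R$ in \cite{bssz}.

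\begin{example}\label{sharp}
Let $X\sub\R^2$ be the graph of $\exp$, so that $X^{alg}=\emptyset$. There are totally real fields $F\sub\R$ of arbitrarily large degree $d$ with discriminant $e^{O(d)}$ \cite{martinet}. Their regulators $R_F$ are at most $e^{O(d)}$, by the class number formula and the bound for the residue of the zeta function in \cite{loub}. Let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d$ be the embeddings of $F$, and for $L>0$ put
\begin{align*}
U&=\{u\in F:\ u\text{ a positive unit, and }\big|\log|\sigma_iu|\big|\le L\text{ for all }i\},\\
Q&=\{x\in F:\ x\text{ an algebraic integer, and }|\sigma_ix|\le e^L\text{ for all }i\}.
\end{align*}
The vectors $(\log|\sigma_iu|)_{i<d}$, for $u$ a positive unit, form a lattice of covolume $R_F$ in $\R^{d-1}$. The set $U$ corresponds to its points in the body given by $|x_i|\le L$ and $|\sum x_i|\le L$, whose volume is at least $(2L)^{d-1}/d$. By Fact \ref{geom}(2), $|U|\ge2^d$ for a suitable $L$ independent of $d$. On the other hand, $U\sub Q$ and $|Q|\le(2e^L+1)^d$, because distinct algebraic integers differ by at least $1$ in some embedding.

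Thus $A=(\log U)\times Q$ is a convex progression of rank $r=2d-1$ with $|A|=e^{O(r)}$, and
$$|X\cap A|\ge|U|\ge2^{r/2}.$$
\end{example}

The convex bodies in this example are not boxes with respect to a basis of the lattice. For boxes with very short sides, Theorem \ref{main} gives no information, and we do not know the truth.

\begin{question}
Let $X\sub\R^n$ be definable and $\epsilon>0$. For arbitrary $g_1,\dots,g_r\in\R^n$, does $X\sm X^{alg}$ contain only $O_{X,\epsilon}(2^{\epsilon r})$ points of the form $\sum_{i\in I}g_i$, with $I\sub\{1,\dots,r\}$?
\end{question}

\end{document}
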